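# Longest tours and polygons in the Euclidean plane are NP-hard

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that finding a longest traveling salesman tour through points in the Euclidean plane is strongly NP-hard. This settles Problem 49 of The Open Problems Project. A second reduction proves strong NP-hardness of the maximum-perimeter simple polygon, the maximum-perimeter polygon with holes, and the longest noncrossing Hamiltonian path. Hardness of the last problem was suspected by Alon, Rajagopalan and Suri in 1993. We also show that a longest tour through $n$ points can be found in time $n^{O(\sqrt n)}$.

## 1. Introduction

Given a finite planar point set $P$, we seek a polygon with vertex set $P$ and extreme perimeter. We may allow self-crossings (a *tour*), require a simple polygon, or allow holes. A *polygon with holes* is a compact connected region bounded by one or more pairwise disjoint simple polygons.

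Minimization is NP-hard for tours and simple polygons [16], and Fekete et al. [11] proved it NP-hard for polygons with holes. The complexity of all three maximization problems has remained open.

### Previous results

**Longest tours (Max TSP).** Barvinok, Fekete, Johnson, Tamir, Woeginger and Woodroofe [5] gave polynomial algorithms for every fixed polyhedral norm. Serdyukov and Barvinok gave polynomial-time approximation schemes in fixed dimension (see [4, 5]). Fekete [9, 5] proved the Euclidean problem NP-hard in dimension at least three. The planar case was left open there. It is Problem 49 in [6] and is still listed as open in [3].

**Noncrossing structures.** Alon, Rajagopalan and Suri [2] suspected that the longest noncrossing matching, Hamiltonian path and spanning tree problems are NP-hard. Dumitrescu and Tóth [7] gave a $2/(\pi+1)$-approximation for paths, and an approximation for simple polygons on a restricted class of inputs. Integer programs for perimeter-optimal polygons appear in [10]. We know of no earlier hardness proof for these maximization problems.

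### New results

Throughout, *strongly NP-hard* has the following precise meaning. It is NP-hard to distinguish $\mathrm{OPT}\ge K+1$ from $\mathrm{OPT}\le K$, given an integer $K$ and $n$ points, no three collinear, whose coordinates are integers bounded by a fixed polynomial in $n$. This excludes a fully polynomial approximation scheme unless P = NP. It also shows that the hardness does not come from comparing sums of square roots.

**Theorem 1.** Max TSP in the Euclidean plane is strongly NP-hard. The same holds in the $\ell_p$ plane for every fixed rational $p>1$.

Together with [5], this classifies Max TSP for rational or infinite $p\ge1$ in every fixed dimension $d\ge2$. It is polynomial for $p\in\{1,\infty\}$ and NP-hard otherwise.

**Theorem 2.** In the Euclidean plane, each of the following is strongly NP-hard to find on a given vertex set:

1. a simple polygon of maximum perimeter;
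2. a polygon with holes of maximum perimeter;
3. a longest noncrossing Hamiltonian path.

**Theorem 3.** A longest tour through $n$ points in the Euclidean plane can be computed in time $n^{O(\sqrt n)}$ on a real RAM with square roots.

The classical exact bound is $O(n^22^n)$ [12]. Subexponential algorithms for Hamiltonicity in general graphs have recently been announced [8]. Theorem 3 does not use them, and we know of no earlier $n^{O(\sqrt n)}$ bound for this problem.

We do not settle the noncrossing matching and spanning tree problems of [2].

### Rounding

The following lemma uses Erdős's modular parabola.

**Lemma 4.** Suppose the coordinates of $n$ rational points, and the number $1/\rho$, are polynomially bounded. In polynomial time one can move each point by at most $\rho$ so that no three are collinear and all coordinates have a polynomially bounded common denominator.

*Proof.* Take a prime $h\in(n,2n]$ and put $Q=\lceil 2h/\rho\rceil$. Move the $k$th point to the nearest point $z/Q$ with $z\in\mathbb Z^2$ and $z\equiv(k,k^2)\pmod h$. The orientation determinant of any three such vectors $z$ is a nonzero Vandermonde determinant modulo $h$. ∎

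It therefore suffices to construct polynomially bounded rational instances with an inverse-polynomial gap $g$, around a threshold computable to inverse-polynomial accuracy. We then apply Lemma 4 with $\rho=o(g/n)$ and scale by $Q$. For Theorem 2 we will also check that rounding preserves the relevant crossings. We always assume that $n$ exceeds a suitable constant.

## 2. Longest tours: proof of Theorem 1

A *grid graph* is a finite induced subgraph of the square lattice. Deciding whether it has a Hamiltonian cycle is NP-complete [14]. As in Fekete's three-dimensional proof [9], we reduce from this problem.

Let $G$ be a grid graph on $n$ vertices. We may assume that it is connected, contains the origin, and has colour classes of equal size. Give the vertex $(a,b)$ the new coordinates $(i,j)=(a+b,a-b)$, so that $|i|,|j|\le n$. Call a vertex *red* if $i,j$ are even and *blue* if they are odd.

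For a red vertex $(i,j)$ and a blue vertex $(i',j')$, both $i-i'$ and $j-j'$ are odd. The vertices are adjacent exactly when both differences are $\pm1$.

### The points

Let $\|\cdot\|$ be the $\ell_p$ norm, and put $w(z)=(1+z,1-z)$. Taylor expansion gives

$$\|w(z)\|=c+\kappa z^2+O(z^4),\qquad c=2^{1/p},\quad \kappa=c(p-1)/2>0. \tag{1}$$

Set $\varepsilon=n^{-4}$. Represent the vertex $v=(i,j)$ by

$$x_v=-\frac{w(\varepsilon i)}{2n+j}\quad\text{if $v$ is red},\qquad\quad x_v=\frac{w(\varepsilon i)}{2n-j}\quad\text{if $v$ is blue}.$$

The factors $1/(2n\pm j)$ lie in $[1/(3n),1/n]$.

Following the star bound in [5], we compare each edge with the detour through the origin. Define its *deficit* by

$$\Delta(u,v)=\|x_u\|+\|x_v\|-\|x_u-x_v\|\ge0.$$

Every tour $T$ has length

$$2\sum_v\|x_v\|-\sum_{uv\in T}\Delta(u,v). \tag{2}$$

### Edges within one colour

Let $u,v$ have the same colour and factors $r,s$. Up to a common sign, their points are within $O(\varepsilon)$ of $rw(0)$ and $sw(0)$. Hence

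$$\Delta(u,v)=2c\min(r,s)+O(\varepsilon)\ge\frac1{3n}. \tag{3}$$

### Edges between the colours

Let $u=(i,j)$ be red and $v=(i',j')$ be blue. Put

$$r=\frac1{2n+j},\qquad s=\frac1{2n-j'},\qquad \tau=\frac{ri+si'}{r+s},\qquad M=4n,\qquad d=j-j'.$$

Since $w$ is affine, $x_v-x_u=(r+s)w(\varepsilon\tau)$. Also,

$$ri^2+si'^2-(r+s)\tau^2=\frac{rs}{r+s}(i-i')^2=\frac{(i-i')^2}{M+d}.$$

Therefore (1) gives

$$\Delta(u,v)=\kappa\varepsilon^2\,\frac{(i-i')^2}{M+d}+O(\varepsilon^4n^3). \tag{4}$$

The reduction rests on the identity

$$\frac{(i-i')^2}{M+d}=\frac{M-d}{M^2-1}+\underbrace{\frac{(i-i')^2-1}{M+d}+\frac{d^2-1}{(M+d)(M^2-1)}}_{f(u,v)}. \tag{5}$$

Recall that $i-i'$ and $d$ are odd, and note that $2n\le M+d\le6n$. Both terms of $f$ are thus nonnegative. They both vanish if $uv\in E(G)$. Otherwise one numerator is at least $8$, and

$$f(u,v)\ge\frac8{6n\cdot16n^2}=\frac1{12n^3}. \tag{6}$$

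The first term on the right of (5) is affine in $j$ and $j'$. Its sum is therefore the same for every tour that alternates between the colours, namely

$$C=\frac{nM-2\sum_{\text{red}}j+2\sum_{\text{blue}}j}{M^2-1}=O(1).$$

### The gap

Put $\Lambda=2\sum_v\|x_v\|-\kappa\varepsilon^2C$. Equations (2)–(6) give three cases.

- A Hamiltonian cycle of $G$ has length $\Lambda+O(n^{-12})$.
- Any other alternating tour has length at most $\Lambda-\frac{\kappa}{12}n^{-11}+O(n^{-12})$.
- A nonalternating tour has length at most $\Lambda-\frac1{4n}$.

So there is a gap of order $n^{-11}$ between the Hamiltonian and non-Hamiltonian cases. The number $\Lambda$ can be approximated to inverse-polynomial accuracy in polynomial time. Lemma 4 completes the proof. ∎

## 3. Noncrossing structures: proof of Theorem 2

We first prove hardness of a planar connectivity problem. We then encode it by noncrossing graphs on rows of labelled points. Finally, we make length maximization enforce the labels.

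### 3.1 Shifters

A *shifter instance* has a left-to-right sequence of gates. A gate of size $q\ge1$ has lower ports $u_0,\dots,u_q$ and upper ports $v_1,\dots,v_q$.

The sequence of all lower ports is partitioned into *blocks*, and so is the sequence of all upper ports. Both partitions are noncrossing, meaning that no two blocks interleave. We require the total number of blocks to be one more than the sum of the gate sizes.

A *setting* $\sigma$ gives each gate a sign. For $1\le j\le q$, a positive gate contributes the edges $v_ju_j$, and a negative gate contributes the edges $v_ju_{j-1}$. Let $H_\sigma$ be the resulting multigraph on the blocks. By the count above, it is connected if and only if it is a tree.

**Lemma 5.** It is NP-hard to decide whether some $H_\sigma$ is connected.

*Proof.* Plesník [17] proved that Hamiltonian cycle is NP-complete in planar digraphs of maximum total degree three. Take such a digraph. We may assume that all indegrees and outdegrees are positive.

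*Step 1: independent binary choices.* Split each vertex into an in-copy and an out-copy. Directed cycle covers correspond to perfect matchings of the resulting bipartite graph, whose components are paths and even cycles.

A path has at most one perfect matching. If some path has none, the answer is no. Otherwise the paths determine a set of forced arcs, and we discard their other arcs. Each even cycle has two perfect matchings. Every original vertex has a copy of degree one. Hence there is a forced arc, and the even cycles give vertex-disjoint cycles of the underlying plane graph.

Forget directions and delete one forced edge. This does not change the number of components of any cycle cover. We now have *fixed* edges and disjoint even cycles, and must choose alternate edges in each cycle. Every choice, together with the fixed edges, has one edge fewer than there are vertices. Some choice is connected exactly when the digraph is Hamiltonian.

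We may assume that the fixed edges form a forest, that the whole graph is connected, and that at least one even cycle is present. The other cases are trivial.

*Step 2: cycles become gates.* Cut each even cycle open by splitting one vertex into two, joined by a new fixed edge. The choice is now between the odd-numbered and even-numbered edges of a path of even length.

Replace every vertex $z$ of this path by three consecutive path vertices $z',z^*,z''$, and add a fixed edge $z'z''$. Either choice contains exactly one of $z'z^*$ and $z^*z''$, and the old edges keep their parity. Thus connectivity and the edge count are preserved.

Name the vertices of the new path $u_0,v_1,u_1,\dots,v_q,u_q$. We arrange that fixed edges leave the $u$'s on the right of the path and the $v$'s on its left, as follows.

- The vertices $z',z''$ have the same kind, so we draw $z'z''$ on their side.
- The vertex $z^*$ has the other kind. The original fixed edge at $z$, if any, is attached to whichever of $z',z^*$ has the correct side.
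- The edge created by cutting the cycle joins $u_0$ to $u_q$ and can leave both on the right.

A thin neighbourhood of the path is now a rectangle with the $u$'s on its bottom side and the $v$'s on its top side. These rectangles are disjoint, and the fixed edges lie outside them.

*Step 3: lining up the gates.* Contract the rectangles to points, subdivide edges as needed, and take a straight-line drawing with the same embedding and distinct abscissas. Pass an otherwise generic $x$-monotone polygonal line through the contracted points. Expand the rectangles again. In a small annulus around each, reroute the line so that it traverses the rectangle from its left side to its right side.

The line crosses fixed edges polynomially many times. Thicken it to a band containing the rectangles, and regard this band as a horizontal strip. Replace each crossing by a gate of size one. Attach its upper port to the upper part of the crossed edge, and both lower ports to the lower part.

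The components of the fixed forest above and below the strip define the blocks. Each contains a port, because the graph is connected. The partitions are noncrossing by planarity. Finally, $H_\sigma$ arises from the corresponding chosen graph by subdividing and contracting forest edges. This preserves connectivity and the difference between the numbers of vertices and edges. ∎

### 3.2 Row systems

A *row system* is a sequence of nonempty words $R_0,\dots,R_m$ over $\{U,D,*\}$. Place the letters of $R_i$ in order on the line $y=i$. A *solution* is a simple 2-regular graph on all the letters such that:

- edges are straight, join consecutive rows, and do not cross;
- both edges at each $U$ go up, and both edges at each $D$ go down.

**Proposition 6.** From a shifter instance one can construct in polynomial time a row system that has a solution and satisfies the following.

1. If some $H_\sigma$ is connected, then some solution is a single cycle.
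2. If some solution bounds a polygon with holes, then some $H_\sigma$ is connected.

We describe the system one *strip* at a time. The strip between two consecutive rows has a lower word and an upper word over $\{2,*\}$. The lower word is the lower row with each $D$ deleted and each $U$ written as $2$. The upper word is the upper row with each $U$ deleted and each $D$ written as $2$.

Conversely, strips can be stacked whenever adjoining words have equally many stars. We identify those stars in order and interleave the other letters arbitrarily. Exponents in words denote repetition.

In a solution, each star has a *value* in each of its two strips: its number of edges there. The two values sum to two. Number the edges of a strip from left to right. In each word, a letter of value $a$ occupies the next $a$ *positions*. The values therefore determine the edges.

A choice of values is valid in a strip exactly when the two words have equal sums and no edge is doubled. A 2 starts at an odd position exactly when an even number of 1's precede it. So the absence of doubled edges is equivalent to:

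> **(P)** If a position is covered by a 2 in both words, then the total number of 1's to its left, in both words together, is odd.

Write a pair of words as (lower | upper). Each of the pairs

$$(1\,2^k\mid 2^k1),\qquad(2^k1\mid1\,2^k),\qquad(1\,2^k1\mid2^{k+1}),\qquad(2^{k+1}\mid1\,2^k1)$$

describes a single path that joins its two 1's and visits all its 2's. We call these pairs *zigzags*.

**Lemma 7.** Let $\mu$ be a noncrossing perfect matching on $2k$ ordered terminals. There is a stack of $k$ strips of polynomial size whose bottom word has no stars and whose top stars are the terminals, with the following property. Its only valid choice of values gives every star value 1, and the resulting graph consists of $k$ paths joining the terminals according to $\mu$.

*Proof.* Every noncrossing perfect matching is obtained by repeatedly inserting an adjacent matched pair. To insert a pair with $a$ old terminals on its left and $b$ on its right, add the strip

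$$\big(\,(22{*})^a\;222\;({*}22)^b\ \big|\ {*}\,(22{*})^{a+b+1}\,\big).$$

By induction, its lower stars have value 1. If its upper stars also have value 1, it consists of $a$ zigzags $(221\mid122)$, one zigzag $(222\mid1221)$, and $b$ zigzags $(122\mid221)$. This performs the insertion.

Suppose instead that some upper star has another value, and take the first such star. It is not the last star, since the sums must agree. Let $t$ be its position when all values are 1. In that case the next two upper 2's cover $t+1,\dots,t+4$, and in each of the three zigzag types a lower 2 covers $t+2,t+3$. Giving the star value 0 or 2 shifts those upper 2's by one position. One of them then covers $t+2,t+3$, which doubles an edge. ∎

*Proof of Proposition 6.* Let $S$ be the sum of $2q+2$ over all gates, and put $N=2S$. We build a strip $A$ and, above it, a strip $B$. Their words are concatenations of the following pieces, one piece per gate. All named letters are stars.

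$$\begin{array}{ll}
B\text{, upper:}&(t_1\,2^{2N+1}\,t_2)\,(t_3\,2^{2N}\,t_4)\cdots(t_{2q-1}\,2^{2N}\,t_{2q})\\[2pt]
B\text{, lower:}&e\,(2^N y_1y_2\,2^N)\cdots(2^N y_{2q-1}y_{2q}\,2^N)\,e'\\[6pt]
A\text{, upper:}&2^N e\,2^N\,y_1\,2^{2N}\,y_2\cdots2^{2N}\,y_{2q}\,2^N e'\,2^N\\[2pt]
A\text{, lower:}&b_0\,2^{2N}\,b_1\,2^{2N}\cdots2^{2N}\,b_{2q+1}
\end{array}$$

Represent the port $u_j$ by the terminals $(b_{2j},b_{2j+1})$, and the port $v_j$ by $(t_{2j-1},t_{2j})$. Within each block, match the right terminal of each port to the left terminal of the next port, and match the two outermost terminals to each other. This gives noncrossing matchings of the $b$'s and of the $t$'s.

Attach the stack of Lemma 7 for the first matching below $A$, and the reflected stack for the second above $B$. All $b$'s and $t$'s are then forced to have value 1.

It remains to find the possible values of the $S$ middle stars. We compare with the *reference* choice, in which they all have value 1. This choice need not be valid. Any other choice moves each letter by at most $S$ positions.

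*Parities in $A$.* In the reference choice, $y_j$ and $b_j$ have the same position. Consider a displayed run of upper 2's that is preceded by exactly $j$ of its gate's $y$'s. In the reference choice it shares at least $2N-1>S$ positions with the lower run between $b_j$ and $b_{j+1}$. The two runs therefore overlap under every choice.

To the left of a common position, the number of lower 1's is $j+1$ modulo 2. By (P), the number of upper 1's is $j$ modulo 2. Comparing the runs on the two sides of each star shows that every $y_j$ has value 1, while $e$ and $e'$ have even values.

*Positions in $A$.* Modulo 2, there are $j-1$ upper 1's before $y_j$ and $j$ lower 1's before $b_j$. So their positions differ by an odd number, of absolute value at most $S$. A position strictly between them would be covered by a 2 in both words and would have an even total number of 1's to its left. This contradicts (P).

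The position of $y_j$ minus that of $b_j$ is therefore $\pm1$. It is the same for all $j$ in one gate, because the spacings agree. Call it the *sign* of the gate.

After deleting zeros, a word with a given sum is determined by the positions of its 1's. On the positions of one gate, the upper word and the resulting zigzags are thus as follows.

| Sign | Upper word | Paths, for $1\le j\le2q$ |
|---|---|---|
| $+$ | $2^{2N+1}(1\,2^{2N})^{2q}$ | $b_0$ to $b_1$, and $y_j$ to $b_{j+1}$ |
| $-$ | $(2^{2N}1)^{2q}\,2^{2N+1}$ | $y_j$ to $b_{j-1}$, and $b_{2q}$ to $b_{2q+1}$ |

Every setting occurs: take $(e,e')=(2,0)$ for a positive gate and $(0,2)$ for a negative gate.

*Strip $B$.* Take any valid choice in $A$. The middle stars have total value $S$ there, and hence total value $S$ in $B$. So the two words of $B$ have equal sums.

After deleting zeros, the lower word of $B$ consists of 2's and adjacent pairs $11$. Each parenthesized upper factor has even sum, so no lower 2 or pair $11$ straddles two factors.

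In the reference choice, the pair $y_{2j-1}y_{2j}$ lies within the factor from $t_{2j-1}$ to $t_{2j}$, with at least $2N-1>S$ positions to spare on each side. It therefore stays within that factor. Each factor thus has the form $(2^a11\,2^b\mid1\,2^{a+b}1)$, which is two zigzags. Hence $B$ is valid and joins each $y_j$ to $t_j$.

*Topology.* We have shown that every solution has a setting $\sigma$, and that every setting has a solution. Push the nonterminal vertices of the $b$-row and the $t$-row slightly into their own strips.

The paths belonging to a block, together with its port intervals, bound a disc. These discs are disjoint. Between the two rows, a positive gate joins $v_j$ to $u_j$ by a band and caps off $u_0$. A negative gate joins $v_j$ to $u_{j-1}$ and caps off $u_q$. The solution is therefore the boundary of a planar thickening $\Sigma$ of $H_\sigma$, with one disc per vertex and one band per edge.

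If $H_\sigma$ is connected, it is a tree. Then $\Sigma$ is a disc and the solution is a single cycle.

Conversely, suppose the solution bounds a polygon with holes. That polygon equals $\Sigma$, since each is the closure of the set of points enclosed by an odd number of the cycles. Thus $\Sigma$ is connected, and so is $H_\sigma$. ∎

### 3.3 Enforcing the row system by length

Let the row system of Proposition 6 have $n$ letters. Number them $\xi=1,\dots,n$, taking the rows from top to bottom and each row from left to right. Put

$$L=n^4,\qquad\delta=\frac1{100L},\qquad\ell=\sqrt{L^2+1}.$$

The *base position* of a letter in row $i$ is $(\xi,i)$ for even $i$ and $(L+\xi,i)$ for odd $i$. Call these the left and right points. An edge between the two sides is *long*. Shifting the odd rows in this way does not change the topology of a solution.

Now move each letter vertically by $\eta$, where

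$$\eta(U)=-\delta,\qquad\eta(D)=\delta,\qquad\eta(*)=0.$$

Finally, apply Lemma 4 with $\rho=n^{-10}$. Rounding changes the length of an $n$-edge graph by $O(n^{-9})$.

**The movements preserve topology.** In base position, a long edge has nonzero slope of magnitude $O(n/L)$. Within either side, its height therefore differs by $o(1)$ from that of its endpoint, and it contains no third point.

The base coordinates are integers and the edge has length at most $2L$. So every third point has distance at least $1/(2L)$ from it. Each point moves by at most $2\delta$, and $4\delta<1/(2L)$. Thus no point meets a nonincident long edge during the linear motion to the final positions. Crossings between long edges are unchanged, and every plane graph of long edges moves by an isotopy.

**The threshold.** For now, prescribe degree two at every point. Define

$$\alpha=\sum_{v\text{ right}}\deg(v)\xi(v)-\sum_{v\text{ left}}\deg(v)\xi(v),\qquad \beta=\sum_{v\text{ a }U\text{ or }D}\deg(v),$$

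$$\Lambda=n\ell+\frac{L\alpha+\delta\beta}{\ell}.$$

Note that $\delta/\ell=\Theta(n^{-8})$.

**Lemma 8.** Every solution has length $\Lambda+O(n^{-9})$. Every other plane graph with the prescribed degrees has length at most $\Lambda-2\delta/\ell+O(n^{-9})$.

*Proof.* We have $\Lambda=nL+O(n^2)$. A graph with an edge that is not long has length at most $(n-1)L+O(n^2)$. So we may assume that all edges are long.

Two long edges cross if their left rows and right rows are in strictly opposite orders. Indeed, in base position their vertical order reverses between the two sides. The edges of a plane graph can therefore be listed so that both their left rows and their right rows are nondecreasing.

This list of row pairs is determined by the degree sums of the rows. A solution exists, so the list agrees with that of a solution. Hence every edge joins consecutive rows.

Before rounding, and up to reflections, such an edge has vector $(L+a,1+b)$, where

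$$a=\xi(\text{right end})-\xi(\text{left end}),\qquad b=\eta(\text{upper end})-\eta(\text{lower end}).$$

Its component along $(L,1)/\ell$ is $\ell+(La+b)/\ell$. Its perpendicular component is $(Lb-a)/\ell=O(n/L)$. Its length is therefore

$$\ell+\frac{La+b}{\ell}+O(n^2/L^3).$$

The numbers $a$ sum to $\alpha$. An edge end at a $U$ or $D$ contributes $\delta$ to the sum of the numbers $b$ if it respects the label, and $-\delta$ otherwise. If $\nu$ edge ends violate their labels, the total length is

$$\Lambda-2\nu\delta/\ell+O(n^{-9}).$$

The graph is a solution exactly when $\nu=0$. ∎

**Polygons.** If some $H_\sigma$ is connected, Proposition 6 and Lemma 8 give a simple polygon of perimeter $\Lambda+O(n^{-9})$. Otherwise no solution bounds a polygon with holes. Then every polygon with holes, including every simple polygon, has perimeter at most $\Lambda-2\delta/\ell+O(n^{-9})$. With Lemma 5, this proves parts 1 and 2.

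**Paths.** The bottom row is $UUU$, and its last letter has $\xi=n$. Before moving and rounding, replace that letter by two $U$'s with $\xi=n$ and $\xi=n+1$. Prescribe degree one at these two points, and recompute $\alpha,\beta,\Lambda$.

Any solution can be split at the replaced letter without creating a crossing. The proof of Lemma 8 therefore applies unchanged. A plane graph with these degrees has length $\Lambda+O(n^{-9})$ if it joins consecutive rows and respects the labels. Otherwise its length is at most $\Lambda-2\delta/\ell+O(n^{-9})$.

We must also exclude paths with other endpoints. A Hamiltonian path has $n$ edges, and as before we may assume they are all long. The original sides had equal size, since a solution exists. The left side now has one extra point, so both endpoints are on the left.

The total horizontal extent of the edges is a constant plus the $\xi$-values of the two endpoints. It equals $nL+\alpha$ for the two new points, and is smaller by at least one for any other pair. The length exceeds this extent by $O(n^3/L)=o(1)$, while $\Lambda=nL+\alpha+o(1)$. Paths with other endpoints thus have length at most $\Lambda-1+o(1)$.

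Consequently, a noncrossing Hamiltonian path of length at least $\Lambda-\delta/\ell$ joins the two new points, uses consecutive rows, and respects the labels. Its endpoints are adjacent in their row, so merging them gives a single-cycle solution. Conversely, splitting a single-cycle solution gives a path of length $\Lambda+O(n^{-9})$. Proposition 6 and Lemma 5 now prove part 3. ∎

## 4. An exact algorithm: proof of Theorem 3

A longest tour can have quadratically many crossings. We show that the complements of its edges, taken within their lines, have only linearly many. We then enumerate cycle separators, as Hwang, Chang and Lee [13] did for shortest tours. A related spherical doubling is used for circle arrangements in [1].

Assume first that no three points of $P$ are collinear, and let $T$ be a longest tour. Call two edges *opposite* if they are opposite sides of a convex quadrilateral.

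**Lemma 9.** Any $k$ edges of $T$ contain at most $2k$ opposite pairs, and no four edges are pairwise opposite.

*Proof.* Orient $T$, and let $a\to b$ and $c\to d$ be opposite. The diagonals of their quadrilateral have strictly greater total length than these two edges. If the diagonals were $ac$ and $bd$, exchanging them for the two edges would give a longer tour. So the diagonals are $ad$ and $cb$.

Suppose two opposite pairs alternate along $T$, in the order

$$a\to b,\qquad a'\to b',\qquad c\to d,\qquad c'\to d'.$$

Exchanging both pairs for their diagonals gives the longer tour

$$d'\cdots a\to d\cdots c'\to b'\cdots c\to b\cdots a'\to d'.$$

This is impossible. The graph of opposite pairs, with its vertices placed on a circle in tour order, is therefore outerplanar. Both claims follow. ∎

We use Miller's separator theorem [15]: a triangulation of the sphere with $N$ vertices and nonnegative vertex weights has a simple cycle of $O(\sqrt N)$ vertices such that each open side has at most $2/3$ of the total weight.

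**Lemma 10.** For $X\subseteq P$ with $|X|=k\ge2$, one can compute in time $k^{O(\sqrt k)}$, without knowing $T$, a family $\mathcal F(X)$ of splits of $X$ into two parts of size at most $3k/4$. Some split in the family has only $O(\sqrt k)$ edges of $T$ between its parts.

*Proof.* For bounded $k$, take all balanced splits. Otherwise, regard the plane as $z=1$ in $\mathbb R^3$. Each $x\in X$ has two *lifts* $\pm\hat x=\pm x/|x|$ on the unit sphere. For each edge $xy$ of $T[X]$, draw the minor great-circle arcs from $\hat x$ to $-\hat y$ and from $-\hat x$ to $\hat y$.

The interiors of these arcs project to the part of the projective line $xy$ outside the segment $xy$. So two arcs can cross only if the corresponding lines meet outside both segments, possibly at infinity. Such edges are opposite. By Lemma 9, there are $O(k)$ crossings, and at most three arcs pass through any point.

Add the three coordinate great circles, and make all lifts and crossings into vertices. In each octant, central projection gives a plane straight-line graph in a triangle. Triangulate it without adding vertices. This produces a geodesic triangulation of the sphere with $O(k)$ vertices.

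All these vertices belong to a known set $W$ of size $O(k^4)$. It consists of the lifts and the pairwise intersections of distinct great circles that are coordinate circles or are spanned by two points of $X$.

Apply Miller's theorem with unit weights on the $2k$ lifts. Set aside the lifts on the cycle, and split the others into two groups by side. Repeat for each group, with weights on that group only, for four rounds in total. We obtain at most 15 cycles of length $O(\sqrt k)$. Each final group has at most $2k(2/3)^4=32k/81$ lifts.

Choose an open side of each cycle, and label each lift by the chosen sides containing it. Each label occurs at most $32k/81+O(\sqrt k)\le k/2$ times. Define the *type* of $x$ as the unordered pair of labels of its lifts. There are boundedly many types, each with at most $k/2$ points. Some union of types therefore has size between $k/4$ and $3k/4$.

If both arcs of an edge avoid all the cycles, its endpoints have the same type. An arc that meets a cycle contains a vertex of that cycle, and each vertex lies on at most three arcs. So only $O(\sqrt k)$ edges join different types.

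To obtain $\mathcal F(X)$, enumerate all lists of at most 15 simple geodesic polygons with $O(\sqrt k)$ vertices from $W$. For each list, try all choices of sides and all balanced unions of types. ∎

*Proof of Theorem 3.* Starting from $P$, recursively generate all parts of all splits in the families $\mathcal F(X)$. Sizes decrease geometrically, so this generates $n^{O(\sqrt n)}$ sets.

Following the splits guaranteed by Lemma 10 gives a recursive decomposition of $T$. The number of tour edges leaving any set of this decomposition is at most

$$b=\sum_{t\ge0}O\Big(\sqrt{(3/4)^tn}\Big)=O(\sqrt n).$$

Thus, for each proper subset $X$ in the decomposition, $T[X]$ partitions $X$ into at most $b$ paths. One-vertex paths are allowed.

A *state* consists of a generated set $X$ and at most $b$ endpoint pairs. For each state, store the longest partition of $X$ into paths with those endpoint pairs found so far. Process the sets by increasing size. For each $X$, try every split in $\mathcal F(X)$, every state for each part, and every set of at most $b$ edges between the parts. The validity and endpoint pairs of the result depend only on these choices. For $X=P$, accept the combinations that form a single cycle.

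By induction, for every proper set $X$ in the decomposition of $T$, the table holds a path system with the endpoint pairs of $T[X]$ and at least its length. The algorithm therefore finds a longest tour. There are $n^{O(\sqrt n)}$ states and transitions.

For degenerate inputs, add $\theta(k,k^2)$ to the $k$th point, where $\theta$ is a positive infinitesimal. Every orientation determinant then has a nonzero coefficient of $\theta^2$. The families $\mathcal F(X)$ depend only on signs of constant-degree polynomials in $\theta$, so they can be computed symbolically.

Some fixed tour is longest for a sequence of positive values $\theta\to0$. It has the required decomposition, and by continuity it is longest for the original points. Running the dynamic program with the original lengths completes the proof. ∎

## References

1. E. Ackerman, G. Damásdi, B. Keszegh, R. Pinchasi, R. Raffay. On the number of digons in arrangements of pairwise intersecting circles. *SoCG*, 2024.
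2. N. Alon, S. Rajagopalan, S. Suri. Long non-crossing configurations in the plane. *SoCG*, 1993; *Fundamenta Informaticae* 22, 1995.
3. G. Aloupis et al. Noncrossing longest paths and cycles. *GD*, 2024. arXiv:2410.05580.
4. A. Barvinok. Two algorithmic results for the traveling salesman problem. *Math. Oper. Res.* 21, 1996.
5. A. Barvinok, S. P. Fekete, D. S. Johnson, A. Tamir, G. J. Woeginger, R. Woodroofe. The geometric maximum traveling salesman problem. *J. ACM* 50, 2003. arXiv:cs/0204024.
6. E. D. Demaine, J. S. B. Mitchell, J. O'Rourke (eds.). *The Open Problems Project*, Problem 49: Planar Euclidean Maximum TSP.
7. A. Dumitrescu, C. D. Tóth. Long non-crossing configurations in the plane. *STACS*, 2010. arXiv:0909.4094.
8. Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Directed Hamiltonicity in subexponential time. arXiv:2612.06420, 2026.
9. S. P. Fekete. Simplicity and hardness of the maximum traveling salesman problem under geometric distances. *SODA*, 1999.
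10. S. P. Fekete, S. Friedrichs, M. Hemmer, M. Papenberg, A. Schmidt, J. Troegel. Area- and boundary-optimal polygonalization of planar point sets. *EuroCG*, 2015.
11. S. P. Fekete et al. Computing nonsimple polygons of minimum perimeter. *J. Comput. Geom.* 8, 2017. arXiv:1603.07077.
12. M. Held, R. M. Karp. A dynamic programming approach to sequencing problems. *J. SIAM* 10, 1962.
13. R. Z. Hwang, R. C. Chang, R. C. T. Lee. The searching over separators strategy to solve some NP-hard problems in subexponential time. *Algorithmica* 9, 1993.
14. A. Itai, C. H. Papadimitriou, J. L. Szwarcfiter. Hamilton paths in grid graphs. *SIAM J. Comput.* 11, 1982.
15. G. L. Miller. Finding small simple cycle separators for 2-connected planar graphs. *J. Comput. Syst. Sci.* 32, 1986.
16. C. H. Papadimitriou. The Euclidean travelling salesman problem is NP-complete. *Theoret. Comput. Sci.* 4, 1977.
17. J. Plesník. The NP-completeness of the Hamiltonian cycle problem in planar digraphs with degree bound two. *Inform. Process. Lett.* 8, 1979.
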